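\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{problem}{Problem}
\newtheorem{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}

\newcommand{\ED}{\mathsf{ED}}
\newcommand{\Ham}{\mathsf{HAM}}
\newcommand{\LCS}{\mathsf{LCS}}
\newcommand{\LT}{\mathsf{LT}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}

\title{Tight bounds for synchronization strings and twins}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In an $\eps$-synchronization string, any two adjacent substrings are nearly as
far apart in edit distance as their lengths permit. Such strings reduce
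insertions and deletions to substitutions and erasures, at a price that depends
on the size of their alphabet.

The smallest alphabet that admits arbitrarily long $\eps$-synchronization
strings was known to have between $\Omega(\eps^{-3/2})$ and $\Oh(\eps^{-2})$
letters. We show that the answer is $\Theta(\eps^{-3/2})$. The same construction
solves the twin problem for large alphabets up to a constant factor: the length
of two disjoint equal subsequences that can be guaranteed in a string of length
$n \ge 6k$ over $k$ letters is $\Theta(n/k^{2/3})$. The previous upper bound was
$\Oh(n/\sqrt{k})$.

On the way we disprove a conjecture of Bukh and Zhou, by showing that two
independent, identically distributed permutations of $n$ letters can have a
longest common subsequence of expected length $\Oh(n^{1/3})$. We also show that
synchronization strings exist over three letters.
\end{abstract}

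\section{Introduction}

Substituting one symbol of a string leaves all the other symbols in place.
Inserting or deleting a symbol shifts them, and this makes the edit distance much
harder to control than the Hamming distance. A general remedy is to add to the
data a fixed pattern that makes shifted alignments expensive. Cohen-Addad,
Feuilloley, and Starikovskaya~\cite{CFS} did so with their \emph{stoppers
transform}, in order to transfer data structure lower bounds from the Hamming
distance to the edit distance. Haeupler and Shahrasbi~\cite{HS17} did so with
\emph{synchronization strings}, in order to turn ordinary error-correcting codes
into codes for insertions and deletions.

In both cases the pattern costs extra letters. For synchronization strings with
error parameter $\eps$, random constructions use $\Oh(\eps^{-2})$ letters. The
exponent $2$ has a simple source: two random strings over $k$ letters have a
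common subsequence that covers a $\Theta(1/\sqrt{k})$ fraction of each. Cheng,
Haeupler, Li, Shahrasbi, and Wu~\cite{CHLSW} proved that $\Omega(\eps^{-3/2})$
letters are necessary, and left the gap open. The same gap appears in
combinatorics on words, in the twin problem of Axenovich, Person, and
Puzynina~\cite{APP}. In both problems the question is whether a long string can
resemble its own shifts much less than a random string does.

\paragraph*{Our results.}
We show that it can, and that the known lower bounds are tight for both problems.
We also disprove a related conjecture on random permutations, and answer the
question of~\cite{CHLSW} about ternary alphabets. Table~\ref{tab:results} lists
the bounds, and Section~\ref{sec:techniques} explains how we obtain them.

\begin{table}[ht]
\centering
\begin{tabular}{|l|c|c|c|}
\hline
\textbf{Quantity} & \textbf{Lower bound} & \textbf{Previous upper bound} &
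\textbf{This paper}\\
\hline\hline
Letters for a given $\eps$ & $\Omega(\eps^{-3/2})$ \cite{CHLSW} &
$\Oh(\eps^{-2})$ \cite{CHLSW,BDG} & $\Oh(\eps^{-3/2})$\\
Guaranteed twins & $\Omega(n/k^{2/3})$ \cite{BZ} &
$\Oh(n/\sqrt{k})$ \cite{APP,BZ} & $\Oh(n/k^{2/3})$\\
Least $\E[\LCS]$, i.i.d.\ permutations & $n^{1/3}$ \cite{HX} &
$\Oh(\sqrt{n})$ (uniform) & $\Oh(n^{1/3})$\\
Letters for some $\eps<1$ & $3$ \cite{CHLSW} & $4$ \cite{CHLSW} & $3$\\
\hline
\end{tabular}
\caption{Known and new bounds. The first and the last row concern
synchronization strings.}
\label{tab:results}
\end{table}

\subsection{Related work and background.}

A substring consists of consecutive symbols, while a subsequence need not. We
write $\LCS(X,Y)$ for the length of a longest common subsequence of $X$ and $Y$.
As is usual for synchronization strings, the edit distance counts insertions and
deletions only, so $\ED(X,Y)=|X|+|Y|-2\,\LCS(X,Y)$.

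\subsubsection{Synchronization strings.}

Let $0<\eps<1$. A string is an \emph{$\eps$-synchronization string} if
$\ED(X,Y)>(1-\eps)(|X|+|Y|)$ whenever $X$ and $Y$ are non-empty and $XY$ is one
of its substrings.

\begin{problem}\label{pb:sync}
\textbf{Alphabet size of synchronization strings.}
Find the least number $A(\eps)$ of letters over which there are
$\eps$-synchronization strings of every length.
\end{problem}

Haeupler and Shahrasbi~\cite{HS17} proved $A(\eps)=\Oh(\eps^{-4})$. Cheng et al.\
improved this to $\Oh(\eps^{-2})$, and showed the following.

\begin{theorem}[\cite{CHLSW}]\label{th:known-sync}
We have $A(\eps)=\Omega(\eps^{-3/2})$. Moreover, $A(\eps)\ge 3$ for every
$\eps<1$, and $A(\eps_0)\le 4$ for some $\eps_0<1$.
\end{theorem}

It will be convenient to work with a closely related property, which originates
in~\cite{HS17} and was named by Bhattacharya et al.~\cite{BDG}.

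\begin{definition}
A \emph{self-matching} of size $t$ in a string $W$ is a sequence of pairs
$(i_1,j_1),\dots,(i_t,j_t)$ such that $i_1<\dots<i_t$, $j_1<\dots<j_t$, and every
pair $(i,j)$ in it satisfies $i\ne j$ and $W[i]=W[j]$. The string $W$ is
\emph{$\eps$-locally self-matching}, or \emph{$\eps$-LSM}, if for every $m$, every
self-matching in a substring of length $m$ has size at most $\eps m$.
\end{definition}

Every string is $\eps$-LSM for $\eps\ge1$. Bhattacharya et al.\ used LSM strings
to embed the Hamming metric into the edit metric at a constant rate. They showed
that $e^2(1+4\eps^{1/4})\eps^{-2}$ letters suffice when $\eps\le1/2$. We use their
result in the following form.

\begin{theorem}[\cite{BDG}]\label{th:crude}
For $0<\eps\le 1/2$, there are $\eps$-LSM strings of every length over any
alphabet with at least $37\eps^{-2}$ letters.
\end{theorem}

\subsubsection{Twins.}

\emph{Twins} of length $t$ in a string are two equal subsequences of length $t$
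that occupy disjoint sets of positions.

\begin{problem}\label{pb:twins}
\textbf{Twins.}
Find the largest number $\LT(k,n)$ such that every string of length $n$ over $k$
letters has twins of length $\LT(k,n)$.
\end{problem}

Axenovich, Person, and Puzynina~\cite{APP} proved $\LT(2,n)=n/2-o(n)$. For large
alphabets and long strings, a random string shows that
$\LT(k,n)=\Oh(n/\sqrt{k})$~\cite{APP,BZ}. The best lower bound is due to Bukh and
Zhou.

\begin{theorem}[\cite{BZ}]\label{th:known-twins}
There is an absolute constant $c>0$ such that $\LT(k,n)\ge c\,n/k^{2/3}$ for all
$n\ge 6k$.
\end{theorem}

\subsubsection{Common subsequences of permutations.}

We view a permutation as a string in which each letter occurs exactly once. Beame
and Huynh-Ngoc~\cite{BH} showed that among any three permutations of $n$ letters,
two have a common subsequence of length at least $n^{1/3}$. In the other
direction, Beame, Blais, and Huynh-Ngoc~\cite{BBH} gave an algebraic construction
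of permutations with short common subsequences. Bukh and Zhou~\cite{BZ} improved
it to a family of about $n^{1/3}$ permutations with pairwise $\LCS$ of order
$n^{1/3}$.

This family is too small to beat random permutations on average. Two independent
samples from it coincide with probability about $n^{-1/3}$, which contributes
about $n^{2/3}$ to the expected $\LCS$. Bukh and Zhou proposed the following.

\begin{conjecture}[\cite{BZ}]\label{conj:BZ}
If $\pi$ and $\pi'$ are independent samples from one distribution on the
permutations of $n$ letters, then $\E[\LCS(\pi,\pi')]\ge\sqrt{n}$.
\end{conjecture}

Houdr\'e and Xu~\cite{HX} proved the inequality with $n^{1/3}$ in place of
$\sqrt n$. Kammoun~\cite{Kam} proved the conjecture for large $n$ when the
distribution is invariant under conjugation.

\subsection{Our results and techniques.}\label{sec:techniques}

Our main result, Theorem~\ref{th:main}, gives $\Oh(k^{-2/3})$-LSM strings of every
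length over $k$ letters.

\paragraph*{Stoppers.}
The transform of~\cite{CFS} halves a string recursively and inserts a block,
called a stopper, at every cut. Each level of the recursion has its own kind of
stopper, which is a repetition of a private letter. Stoppers of different kinds
have nothing in common, so a good alignment has to match a stopper with one of the
same kind. The analysis then proceeds by induction.

Our mechanism resembles that of~\cite{CFS}, but we need different stoppers. They may
not repeat a letter, and we cannot afford a private alphabet for each kind. For a
prime $p$, we use $p^2$ kinds of stoppers of length $p^2$. Private alphabets would
take $p^4$ letters. We use $p^3$, and stoppers of different kinds still have an
$\LCS$ of constant length. The kinds are the planes of $\F_p^3$ that underlie the
permutations of~\cite{BBH,BZ} (Section~\ref{sec:stoppers}).

\paragraph*{Random permutations.}
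Each of these planes consists of $p$ rows. The bound for two different planes
depends only on the order of the rows. It leaves us free to choose the order of
the planes and the order inside each row. Choosing both at random already refutes
Conjecture~\ref{conj:BZ} (Theorem~\ref{th:perm}).

\paragraph*{The recursion.}
We then order every row by a permutation from Theorem~\ref{th:perm}, so that even
two stoppers of the same kind have an $\LCS$ of only $\Oh(p^{4/3})$. Our string is
a concatenation of stoppers. A large self-matching in it induces a self-matching
in the sequence of kinds. That sequence uses only $p^2$ letters, and we construct
it recursively. One step of the recursion turns a bound $k^{-\alpha}$, with
$\alpha\le 2/3$, into the bound $k^{-(2\alpha+2/3)/3}$. The fixed point is
$\alpha=2/3$. A random colouring of the rows keeps constant factors from
accumulating (Section~\ref{sec:main}). We derive the consequences for
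synchronization strings and twins in Section~\ref{sec:applications}.

\section{Stoppers over a shared alphabet}\label{sec:stoppers}

We begin with a standard way to bound common subsequences block by block. Call a
set of pairs of integers a \emph{chain} if any two of its pairs are comparable in
the coordinatewise order.

\begin{fact}\label{fact:chain}
Let $X=X_1\cdots X_s$ and $Y=Y_1\cdots Y_s$. Fix a common subsequence, together
with an occurrence of it in each string. The pairs $(i,j)$ such that a symbol of
$X_i$ is matched to a symbol of $Y_j$ form a chain of size at most $2s-1$. Each
such pair accounts for at most $\LCS(X_i,Y_j)$ matches.
\end{fact}

The bound on the size holds because $i+j$ strictly increases along a chain.

Let $p$ be a prime. We identify $\F_p$ with $\{0,\dots,p-1\}$, ordered as
integers. Our letters are the points $v=(x,y,z)$ of $\F_p^3$. For $a\in\F_p$,
define
\[
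f_a(v)=a^2x+2ay+z \qquad\text{and}\qquad g_a(v)=ax+y ,
\]
with values in $\F_p$. The map $v\mapsto(f_a(v),g_a(v),x)$ is a bijection of
$\F_p^3$. For all $a,b\in\F_p$ we have
\begin{equation}\label{eq:identity}
f_a(v)-f_b(v)=(a-b)\bigl(g_a(v)+g_b(v)\bigr).
\end{equation}

\begin{definition}
A \emph{kind} is a pair $(a,u)\in\F_p^2$. Its \emph{plane} is the set
$\{v: f_a(v)=u\}$. A point $v=(x,y,z)$ of this plane lies in \emph{row} $g_a(v)$
and \emph{column} $x$. A \emph{run} of kind $(a,u)$ is a string of distinct points
of the plane along which the row never decreases.
\end{definition}

The next lemma is the core of the construction of Bukh and Zhou~\cite{BZ}, which
builds on~\cite{BBH}. We include its proof.

\begin{lemma}\label{lem:runs}
If $X$ and $Y$ are runs of different kinds, then $\LCS(X,Y)\le2$.
\end{lemma}

\begin{proof}
Let the kinds be $(a,u)$ and $(b,w)$. If $a=b$, the two planes are disjoint.
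Suppose that $a\ne b$. By~\eqref{eq:identity}, every point $v$ of both planes
satisfies $g_a(v)+g_b(v)=(u-w)/(a-b)$ in $\F_p$. As a sum of integers,
$g_a(v)+g_b(v)$ lies in $[0,2p-2]$, so it takes at most two values on these
points.

Along a common subsequence neither $g_a$ nor $g_b$ decreases. Hence two of its
points with the same integer sum agree in both $g_a$ and $g_b$. Since $a\ne b$,
they agree in $x$ and $y$, and since they agree in $f_a$, they are equal. A run
does not repeat a point, so each of the two sums occurs at most once.
\end{proof}

\subsection{First application: random permutations.}

\begin{theorem}\label{th:perm}
For every $n\ge1$ there is a distribution $\mu_n$ on the permutations of $n$
letters such that two independent samples $\pi,\pi'$ satisfy
$\E[\LCS(\pi,\pi')]\le 60\,n^{1/3}$.
\end{theorem}

\begin{proof}
By Bertrand's postulate there is a prime $p$ with $n^{1/3}\le p\le 2n^{1/3}$. We
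define a random permutation of $\F_p^3$. Restricting it to a fixed set of $n$
letters gives $\mu_n$, and does not increase any $\LCS$.

Choose $a\in\F_p$ and two bijections $\alpha,\beta:\F_p\to\F_p$, independently and
uniformly. List the points $v=(x,y,z)$ in the lexicographic order of
\[
\bigl(\alpha(f_a(v)),\ g_a(v),\ \beta(x)\bigr).
\]
The result is a concatenation of $p$ runs, one of each kind $(a,u)$ with
$u\in\F_p$. Let $\pi$ and $\pi'$ be two independent samples, with parameters
$(a,\alpha,\beta)$ and $(a',\alpha',\beta')$.

\textbf{Case $a\ne a'$.} No kind occurs in both permutations. By
Fact~\ref{fact:chain} and Lemma~\ref{lem:runs}, we have
$\LCS(\pi,\pi')\le2(2p-1)$.

\textbf{Case $a=a'$.} Let $L(\alpha,\alpha')$ be the size of a largest subset of
$\F_p$ that $\alpha$ and $\alpha'$ put in the same order. A common subsequence
visits at most $L(\alpha,\alpha')$ planes, at most $p$ rows in each plane, and at
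most $L(\beta,\beta')$ points in each row. Therefore
\[
\LCS(\pi,\pi')\le L(\alpha,\alpha')\cdot p\cdot L(\beta,\beta').
\]
By the union bound,
\[
\Pr[L(\alpha,\alpha')\ge m]\le\binom pm\frac1{m!}\le
\left(\frac{e^2p}{m^2}\right)^m ,
\]
which is at most $2^{-m}$ for $m\ge4\sqrt p$. Hence
$\E[L(\alpha,\alpha')]\le4\sqrt p+1\le5\sqrt p$. The variable $L(\beta,\beta')$ is
an independent copy of $L(\alpha,\alpha')$, so the expected $\LCS$ in this case is
at most $25p^2$.

The second case has probability $1/p$. In total,
$\E[\LCS(\pi,\pi')]\le4p+25p\le58\,n^{1/3}$.
\end{proof}

Thus Conjecture~\ref{conj:BZ} fails for all large $n$. Together with the lower
bound of~\cite{HX}, the theorem shows that the least possible expectation is
$\Theta(n^{1/3})$.

\section{Upper bound for locally self-matching strings}\label{sec:main}

\subsection{Theorem and proof outline.}

\begin{theorem}\label{th:main}
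There is an absolute constant $\gamma$ such that, for every $k\ge1$, there are
$\gamma k^{-2/3}$-LSM strings of every length over $k$ letters.
\end{theorem}

We first choose many ways to list a plane, called layouts, any two of which have a
short $\LCS$. A stopper is a plane listed according to a layout. Next we define a
transform that replaces each letter of a string over $p^2$ letters by a stopper of
the corresponding kind, and we bound the self-matchings of its output. The theorem
then follows by induction on $k$.

The construction has an integer parameter $C\ge1$, the number of colours. It is an
absolute constant, which we fix in Section~\ref{sec:wrap}.

\subsection{Definition of the layouts and of the stoppers.}

A \emph{layout} is a permutation of the grid $\F_p\times\F_p$ of the following
form. Each row $r$ has a colour $\chi(r)\in\{1,\dots,C\}$ and a permutation
$\pi_r$ of the columns. We list the rows of colour $1$ in increasing order, then
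the rows of colour $2$ in increasing order, and so on. The cells of row $r$ appear
consecutively, in the order $\pi_r$. The rows of colour $i$ form the $i$-th
\emph{part} of the layout, which may be empty.

\begin{lemma}\label{lem:layouts}
For every $C$ there is $p_0\ge2$ with the following property. For each prime
$p\ge p_0$, there is a family $\mathcal L$ of
$\lfloor\exp(p^{1/4})\rfloor\ge37p^4$ layouts in which any two members have an
$\LCS$ of at most $240\,p^{4/3}/C$.
\end{lemma}

\begin{proof}
Choose the layouts independently at random. In each of them, choose the colours
$\chi(r)$ uniformly and the permutations $\pi_r$ from the distribution $\mu_p$ of
Theorem~\ref{th:perm}, all independently.

Consider two of the layouts, given by $(\chi,(\pi_r)_r)$ and $(\chi',(\pi'_r)_r)$,
and two colours $i,j$. The $\LCS$ of part $i$ of the first and part $j$ of the
second is at most
\[
Z_{ij}=\sum_{r\in\F_p}\mathbf 1[\chi(r)=i,\ \chi'(r)=j]\cdot\LCS(\pi_r,\pi'_r).
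\]
The variable $Z_{ij}/p$ is a sum of $p$ independent variables with values in
$[0,1]$. By Theorem~\ref{th:perm}, its expectation is at most
$M=60\,p^{1/3}/C^2$. The multiplicative Chernoff bound gives
\[
\Pr[Z_{ij}\ge2Mp]\le e^{-M/3}=\exp(-20\,p^{1/3}/C^2).
\]
There are at most $C^2\exp(2p^{1/4})$ choices of two layouts and two colours. For
large $p$, the union bound shows that with positive probability $Z_{ij}<2Mp$ holds
for all of them. In that case Fact~\ref{fact:chain} bounds the $\LCS$ of any two
layouts by $(2C-1)\cdot2Mp\le240\,p^{4/3}/C$. Finally,
$\lfloor\exp(p^{1/4})\rfloor\ge37p^4$ for large $p$.
\end{proof}

Fix a prime $p\ge p_0$ and such a family $\mathcal L$. For a kind $\kappa$ and a
layout $\lambda\in\mathcal L$, the \emph{stopper} $S(\kappa,\lambda)$ is obtained
from $\lambda$ by replacing each cell $(r,x)$ with the point in row $r$ and column
$x$ of the plane of $\kappa$. It consists of $p^2$ distinct letters.

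\begin{lemma}\label{lem:stoppers}
For all kinds $\kappa,\kappa'$ and all $\lambda,\lambda'\in\mathcal L$,
\[
\LCS\bigl(S(\kappa,\lambda),S(\kappa',\lambda')\bigr)\le
\begin{cases}
4C & \text{if }\kappa\ne\kappa',\\
240\,p^{4/3}/C & \text{if }\kappa=\kappa'\text{ and }\lambda\ne\lambda',\\
p^2 & \text{if }\kappa=\kappa'\text{ and }\lambda=\lambda'.
\end{cases}
\]
\end{lemma}

\begin{proof}
A stopper of kind $\kappa$ is a concatenation of $C$ runs of kind $\kappa$, one
for each part of its layout. If $\kappa\ne\kappa'$, Fact~\ref{fact:chain} and
Lemma~\ref{lem:runs} give the bound $2(2C-1)$. If $\kappa=\kappa'$, both stoppers
use the same bijection between cells and points, so their $\LCS$ equals
$\LCS(\lambda,\lambda')$.
\end{proof}

\subsection{Definition of the transform.}

Let $K$ be a string of length $n$ whose letters are the $p^2$ kinds. As
$|\mathcal L|\ge37p^4$, Theorem~\ref{th:crude} gives a $p^{-2}$-LSM string
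$\Lambda$ of length $n$ over the alphabet $\mathcal L$. Let $B_i$ be the stopper
$S(K[i],\Lambda[i])$ with the bit $i\bmod2$ attached to each of its symbols.
Define
\[
\tau(K)=B_1B_2\cdots B_n .
\]
This is a string of length $np^2$ over $2p^3$ letters. The string $\Lambda$ only
determines the order of the symbols, so its large alphabet costs nothing.

\subsection{Self-matchings of the transformed string.}

A self-matching of $\tau(K)$ may match different pieces of one block to several
other blocks. On the level of blocks it therefore induces a chain, which need not
be a matching. The next lemma shows that this loses only a factor of three.

\begin{lemma}\label{lem:chains}
Let $W$ be $\eps$-LSM, and let $I$ be an interval of $s$ positions of $W$. Let
$\Gamma\subseteq I\times I$ be a chain in which every pair $(i,j)$ satisfies
$i\ne j$ and $W[i]=W[j]$. Then $|\Gamma|\le3\eps s$.
\end{lemma}

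\begin{proof}
List $\Gamma$ in increasing order as $(i_1,j_1),(i_2,j_2),\dots$, and divide the
indices into three groups.

The first group contains $t=1$ and every $t$ with $i_t>i_{t-1}$ and $j_t>j_{t-1}$.
Each of these pairs exceeds all earlier pairs in both coordinates. Hence they form
a self-matching within $I$.

The second group contains every $t$ with $i_t=i_{t-1}$. For such $t$ we have
$j_{t-1}<j_t$ and $W[j_{t-1}]=W[i_t]=W[j_t]$. If $t<t'$ both belong to this group,
then $j_{t-1}<j_t\le j_{t'-1}<j_{t'}$. Hence the pairs $(j_{t-1},j_t)$ form a
self-matching within $I$.

The third group contains every $t$ with $j_t=j_{t-1}$, and is symmetric to the
second. Each group thus has at most $\eps s$ elements.
\end{proof}

\begin{lemma}\label{lem:transform}
If $K$ is $\eps$-LSM, then $\tau(K)$ is $\eps'$-LSM for
\[
\eps'=\frac1{p^2}\left(33\,C+\frac{2160\,\eps\,p^{4/3}}{C}\right).
\]
\end{lemma}

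\begin{proof}
Consider a non-empty self-matching in a substring of $\tau(K)$ of length $m$. A
block does not repeat a letter, and consecutive blocks carry different bits. So a
whole block lies between any two matched positions, and $m>p^2$. The substring
therefore meets $s\le m/p^2+2\le3m/p^2$ blocks.

Let $\Gamma$ be the set of pairs $(i,j)$ such that some pair of the self-matching
has its first position in $B_i$ and its second position in $B_j$. All of them have
$i\ne j$. By Fact~\ref{fact:chain}, the set $\Gamma$ is a chain of fewer than $2s$
pairs, and $(i,j)$ accounts for at most $\LCS(B_i,B_j)$ matches. We follow the
three cases of Lemma~\ref{lem:stoppers}.

\textbf{Case (a): $K[i]\ne K[j]$.} There are fewer than $2s$ such pairs. They
account for at most $2s\cdot4C=8Cs$ matches.

\textbf{Case (b): $K[i]=K[j]$ and $\Lambda[i]\ne\Lambda[j]$.} By
Lemma~\ref{lem:chains} applied to $K$, there are at most $3\eps s$ such pairs.
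They account for at most $720\,\eps s\,p^{4/3}/C$ matches.

\textbf{Case (c): $K[i]=K[j]$ and $\Lambda[i]=\Lambda[j]$.} By
Lemma~\ref{lem:chains} applied to $\Lambda$, there are at most $3s/p^2$ such
pairs. They account for at most $3s$ matches.

The size of the self-matching is thus at most
\[
s\left(8C+3+\frac{720\,\eps\,p^{4/3}}{C}\right)
\le\frac{3m}{p^2}\left(11C+\frac{720\,\eps\,p^{4/3}}{C}\right)=\eps'm.
\qedhere
\]
\end{proof}

\subsection{Wrapping up.}\label{sec:wrap}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Set $C=30240$, let $p_0$ be given by Lemma~\ref{lem:layouts}, and set
$\gamma=\max\{462\,C,\ 7p_0^2\}$. We use induction on $k$, and the inequality
$16^{2/3}<7$.

If $k<16p_0^3$, then $\gamma k^{-2/3}\ge1$ and every string has the required
property.

Let $k\ge16p_0^3$. By Bertrand's postulate there is a prime $p$ with
$(k/16)^{1/3}\le p\le2(k/16)^{1/3}$. It satisfies
\[
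p\ge p_0,\qquad 2p^3\le k,\qquad p^{-2}\le7k^{-2/3}.
\]
Since $p^2<k$, the induction hypothesis gives strings $K$ of every length over
$p^2$ letters that are $\eps$-LSM for $\eps=\gamma p^{-4/3}$. The string $\tau(K)$
uses at most $k$ letters. By Lemma~\ref{lem:transform}, it is $\eps'$-LSM for
\[
\eps'=\frac1{p^2}\left(33\,C+\frac{2160\,\gamma}{C}\right)
\le\left(231\,C+\frac{15120\,\gamma}{C}\right)k^{-2/3}
\le\left(\frac\gamma2+\frac\gamma2\right)k^{-2/3}.
\]
Prefixes inherit this property, so we obtain strings of every length.
\end{proof}

\begin{remark}
The colours make the induction close. More colours worsen the bound for different
kinds, which is paid once, and improve the bound for equal kinds, which multiplies
the recursive term. With a single colour, our analysis would lose a constant factor
on each of the $\Oh(\log\log k)$ levels. The resulting constant $\gamma$ is very
large, and we have not tried to optimise it.
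\end{remark}

\section{Bounds for synchronization strings and twins}\label{sec:applications}

\subsection{Large alphabets.}

We can now answer Problems~\ref{pb:sync} and~\ref{pb:twins} up to constant
factors.

\begin{corollary}\label{cor:sync}
We have $A(\eps)=\Theta(\eps^{-3/2})$.
\end{corollary}

\begin{proof}
The lower bound is in Theorem~\ref{th:known-sync}. For the upper bound,
Theorem~\ref{th:main} gives $(\eps/3)$-LSM strings of every length over
$\lceil(3\gamma/\eps)^{3/2}\rceil$ letters. Let $XY$ be a substring of length $m$
of such a string, with $X$ and $Y$ non-empty. A common subsequence of $X$ and $Y$
is a self-matching in $XY$, so $\LCS(X,Y)\le\eps m/3$. Hence
$\ED(X,Y)\ge(1-2\eps/3)m>(1-\eps)m$.
\end{proof}

\begin{corollary}\label{cor:twins}
For $n\ge6k$ we have $\LT(k,n)=\Theta(n/k^{2/3})$, with absolute implied
constants.
\end{corollary}

\begin{proof}
The lower bound is Theorem~\ref{th:known-twins}. Twins of length $t$ form a
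self-matching of size $t$. Hence the string of length $n$ given by
Theorem~\ref{th:main} has no twins longer than $\gamma n/k^{2/3}$.
\end{proof}

The theorem also determines how many letters are needed to make the edit distance
imitate the Hamming distance by indexing. This is an approximate counterpart of the
stoppers transform that preserves the length. For a string $W$ of length $n$ and
$X\in\{0,1\}^n$, let $X^W$ be the string $(X[1],W[1])\cdots(X[n],W[n])$. Indexing
in this way is due to Haeupler and Shahrasbi~\cite{HS17}. Let $\Ham$ denote the
Hamming distance.

\begin{corollary}\label{cor:embedding}
Let $0<\eps<1$. The least number of letters over which, for every $n$, some string
$W$ of length $n$ satisfies
\begin{equation}\label{eq:embedding}
2(1-\eps)\Ham(X,Y)\le\ED(X^W,Y^W)\le2\,\Ham(X,Y)
\qquad\text{for all }X,Y\in\{0,1\}^n
\end{equation}
is $\Theta(\eps^{-3/2})$.
\end{corollary}

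\begin{proof}
By Theorems~\ref{th:main} and~\ref{th:known-twins}, it is enough to show
that~\eqref{eq:embedding} holds exactly when $W$ is $\eps$-LSM. The right-hand
inequality holds for every $W$.

Suppose that $W$ is $\eps$-LSM, and fix a longest common subsequence of $X^W$ and
$Y^W$. The positions that are not matched to themselves form maximal intervals.
These intervals contain every position where $X$ and $Y$ differ, and no match
leaves its interval. The matches inside an interval of length $m$ form a
self-matching of $W$, so the interval contributes at least $2(1-\eps)m$ to the edit
distance. Summing over the intervals gives the left-hand inequality.

Conversely, assume~\eqref{eq:embedding}, and take a self-matching of size $t$
within an interval $I$ of length $m$. We choose $X$ and $Y$ to be zero outside $I$.
We require $X[i]\ne Y[i]$ for all $i\in I$, and $X[i]=Y[j]$ for every pair $(i,j)$
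of the self-matching. A cycle in the graph of these constraints would give a
periodic point of the partial map $i\mapsto j$. This map is increasing and has no
fixed point, so there is no cycle, and the constraints can be satisfied. Then
$\Ham(X,Y)=m$ and $\ED(X^W,Y^W)\le2(m-t)$, which gives $t\le\eps m$.
\end{proof}

\subsection{Three letters.}

We finish with the other end of the range of $\eps$. The argument does not use
Theorem~\ref{th:main}, but it again relies on blocks that can only be matched to
blocks of the same kind. A string is \emph{square-free} if it has no non-empty
substring of the form $XX$. The blocks come from a classical result of Brandenburg.

\begin{theorem}[\cite{Bra}]\label{th:morphism}
There are an integer $\ell\ge1$ and a map $h$ from a four-letter alphabet to
ternary strings of length $\ell$ such that $h(W)=h(W[1])\cdots h(W[n])$ is
square-free for every square-free string $W$ of any length $n$.
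\end{theorem}

\begin{theorem}\label{th:ternary}
There is $\eps<1$ such that $A(\eps)=3$.
\end{theorem}

\begin{proof}
Let $W$ be an arbitrarily long $\eps_0$-synchronization string over four letters,
given by Theorem~\ref{th:known-sync}, and let $\delta=1-\eps_0$. The string $W$ is
square-free, and hence so is $T=h(W)$. We call the images of the symbols of $W$ the
blocks of $T$.

We claim that every occurrence of a string $h(a)$ in $T$ is a block that comes from
the letter $a$. The map $h$ is injective, because $h(ab)$ is square-free for
$a\ne b$. Suppose that an occurrence straddles two consecutive blocks $h(b)h(c)$,
where necessarily $b\ne c$. Then $h(a)=PQ$, where $P$ is a non-empty suffix of
$h(b)$ and $Q$ is a non-empty prefix of $h(c)$. If $a\ne b$, then $h(ba)$ contains
$PP$. Otherwise $a\ne c$, and $h(ac)$ contains $QQ$. Both cases contradict
Theorem~\ref{th:morphism}, which proves the claim.

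Now let $XY$ be a substring of $T$ of length $m$, with $X$ and $Y$ non-empty. Let
$D=\ED(X,Y)$. As $T$ is square-free, $D\ge1$. Let $X'$ be the substring of $W$ whose
blocks lie entirely in $X$, and let $Y'$ be the substring whose blocks meet $Y$.
Then $X'Y'$ is a substring of $W$, of some length $s\ge1$, and
\[
|X'|\ge|X|/\ell-2,\qquad |Y'|\le|Y|/\ell+2,\qquad m<(s+1)\ell\le2s\ell .
\]

Fix a longest common subsequence of $X$ and $Y$. Call a block of $X$ intact if all
its symbols are matched, and matched to consecutive positions of $Y$. Each of the
$D$ unmatched symbols spoils at most one block, so at least $|X'|-D$ blocks are
intact. By the claim, each intact block is matched to a block of the same letter.
Hence $\LCS(X',Y')\ge|X'|-D$. Since $|Y|-|X|\le D$, we obtain
\[
\ED(X',Y')\le|Y'|-|X'|+2D\le D/\ell+4+2D\le7D .
\]
On the other hand, $\ED(X',Y')\ge\delta s$. This follows from the choice of $W$ if
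$X'$ is non-empty, and is immediate otherwise. Therefore $D>\delta m/(14\ell)$. So
$T$ and its prefixes are $\eps$-synchronization strings for
$\eps=1-\delta/(14\ell)$. Two letters never suffice, by
Theorem~\ref{th:known-sync}.
\end{proof}

\end{document}
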